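\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E\,}}
\def\PPP{{\mathscr P}}
\def\<{\langle}
\def\>{\rangle}
\def\ee{{\epsilon}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Lipschitz extension, Wasserstein spaces and submetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\PPP_p(M)$ be the $L^p$-Wasserstein space over a length space $M$, where $1<p<\infty$. We determine how much the Lipschitz constant has to grow when a map with values in $\PPP_p(M)$ is extended. For the worst $M$ the loss is of order
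\begin{enumerate}[(a)]
\item $\log N/\log\log N$ for maps defined on $N$ points of a metric space,
\item $\sqrt n$ for maps defined on a subset of $\R^n$,
\item $n$ for maps defined on a subset of an $n$-dimensional normed space, if $p\ge2$.
\end{enumerate}
Thus the extension bounds of Johnson--Lindenstrauss--Schechtman and Lee--Naor hold for Wasserstein targets and are sharp for them.

The loss is unbounded already for $M=\R^3$: there is a Lipschitz map from a subset of Hilbert space to $\PPP_p(\R^3)$ with no Lipschitz extension. We also disprove a conjecture of V.~Zolotov on Markov type and submetries with finite fibers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be metric spaces. We denote by $e(X,Y)$ the infimum of all $K$ such that every $L$-Lipschitz map from a finite subset of $X$ to $Y$ has a $KL$-Lipschitz extension to $X$. We denote by $e_N(Y)$ the analogous constant for all spaces $X$ at once and subsets with at most $N$ points.

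Ball \cite{Ball} proved that $e(X,Y)<\infty$ if $X$ has Markov type $2$ and $Y$ is a $2$-uniformly convex Banach space. Mendel and Naor \cite{MN} extended this to barycentric targets of metric Markov cotype $2$. It was recently shown that $\ell_1$ is such a target \cite{OAI}. Zolotov \cite{Zol} proved that the Wasserstein space $\PPP_p(\R^d)$ has Markov type $2$ for $p\ge2$, with constant $1$ for $p=2$. Hence these theorems apply to maps \emph{from} Wasserstein spaces.

Wasserstein spaces are also natural targets. They have Lipschitz barycenters, given by mixing measures. The space $\PPP_2(\R)$ is a closed convex subset of a Hilbert space, so Kirszbraun's theorem applies to it. Extensions of $\PPP_2$-valued boundary data appear in the theory of harmonic maps \cite{Lav}. This leads to the following question.

\begin{Question}\label{Quest}
How large can $e(X,\PPP_p(M))$ and $e_N(\PPP_p(M))$ be? In particular, is $e(\ell_2,\PPP_2(\R^d))$ finite?
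\end{Question}

For an arbitrary Banach space $Z$ there are three classical estimates. Johnson, Lindenstrauss and Schechtman \cite{JLS} proved that $e(X,Z)\le Cn$ for every $n$-dimensional normed space $X$. Lee and Naor \cite{LN} proved that $e(\ell_2^n,Z)\le C\sqrt n$ and $e_N(Z)\le C\log N/\log\log N$. To our knowledge none of the three is known to be sharp. The best lower bounds we know are of order $\sqrt n$, $n^{1/4}$ and $\sqrt{\log N}$ respectively, see \cite{Naor,MN,NR}.

These extensions are weighted averages of the given values, and the method carries over to targets whose barycenter map is Lipschitz for the $L^1$-Wasserstein distance \cite{Ohta}. It does not apply to $\PPP_p(M)$ with $p>1$, where moving mass $\ee$ a unit distance costs $\ee^{1/p}$. We show that the estimates hold nevertheless, and that for Wasserstein targets they are the right ones.

\begin{theorem}\label{Upper}
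Let $1<p<\infty$ and let $M$ be a complete separable length space. Then
\begin{enumerate}
\item $e_N(\PPP_p(M))\le C_p\log N/\log\log N$ for $N\ge16$,
\item $e(\ell_2^n,\PPP_p(M))\le C_p\sqrt n$,
\item $e(X,\PPP_p(M))\le C_p\,n$ for every $n$-dimensional normed space $X$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Lower}
There is a compact geodesic space $M_0$ such that for all $1<p<\infty$
\begin{enumerate}
\item $e_N(\PPP_p(M_0))\ge c_p\log N/\log\log N$ for $N\ge16$,
\item $e(\ell_2^n,\PPP_p(M_0))\ge c_p\sqrt n$,
\item $e(\ell_1^n,\PPP_p(M_0))\ge c\,n$ if $p\ge2$.
\end{enumerate}
\end{theorem}

A Banach space $Z$ is a $1$-Lipschitz retract of $\PPP_p(Z)$, so Theorem \ref{Upper} contains the three classical estimates. Theorem \ref{Lower} does not settle their sharpness for Banach targets. That would require the case $p=1$, and our constant $c_p$ tends to zero like $\sqrt{p-1}$.

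The obstruction in Theorem \ref{Lower} is the following. For $p>1$, mass on a graph can move at bounded cost only along the edges that it already occupies. If the graph is drawn in $\R^n$, then any fixed distribution of edges is almost orthogonal to most directions. The same mechanism can be built inside $\R^3$, and it answers the second part of Question \ref{Quest} for $d\ge3$.

\begin{theorem}\label{Eucl}
For $1<p<\infty$, $d\ge3$ and $N\ge16$ we have
$$e(\ell_2^n,\PPP_p(\R^d))\ge c_p\,n^{\frac1{2p}},\qquad
e_N(\PPP_p(\R^d))\ge c_p\Big(\frac{\log N}{\log\log N}\Big)^{\frac1p}.$$
\end{theorem}

As $p\to1$ these exponents approach those of Theorem \ref{Upper}. For fixed $p$ a gap remains.

\begin{Corollary}\label{NoBall}
Let $1<p<\infty$ and $d\ge3$.
\begin{enumerate}
\item There is a Lipschitz map from a subset of $\ell_2$ to $\PPP_p(\R^d)$ which has no Lipschitz extension to $\ell_2$.
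\item If $p\le2$, then $\PPP_p(\R^d)$ does not have metric Markov cotype $2$.
\end{enumerate}
\end{Corollary}

The Markov type of Wasserstein spaces was obtained in \cite{Zol} from the fact that finite coverings and quotients by finite groups do not increase the Markov type $2$ constant $M_2$. It was conjectured there \cite[Section 7]{Zol} that the same holds for every submetry with finite fibers. We show that no inequality of this kind holds, even with a loss.

\begin{theorem}\label{Subm}
For every finite connected graph $Y$ with its path metric there exist a finite metric space $X$ with $M_2(X)\le1680$ and a submetry $X\to Y$.
\end{theorem}

Indeed, the constants $M_2(Y)$ are unbounded when $Y$ runs over Hamming cubes, see \cite[Section 7]{Zol}.

\subsection*{Organization of the paper}
Section \ref{Prelim} fixes notation and reduces the extension problem to measures on graphs. Section \ref{Graphs} constructs Lipschitz families of such measures. Theorem \ref{Upper} is proved in Section \ref{SecUpper}. Section \ref{SecLower} contains a trace estimate and the proof of Theorem \ref{Lower}. In Section \ref{SecEucl} we prove Theorem \ref{Eucl} and Corollary \ref{NoBall}. Section \ref{SecSubm} gives the proof of Theorem \ref{Subm} and two open questions.

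\section{Definitions, preliminaries and notation}\label{Prelim}

Throughout, $1<p<\infty$ and $q=p/(p-1)$. The letters $C,c$ denote positive absolute constants, and $C_p,c_p$ denote positive constants depending only on $p$. We write $B(x,r)$ for a closed ball.

The space $\PPP_p(M)$ consists of the Borel probability measures on $M$ with finite $p$-th moment. The distance $W_p(\mu,\nu)$ is the infimum of $\|d(y,y')\|_{L_p(\pi)}$ over all couplings $\pi$ of $\mu$ and $\nu$. We use three standard facts for a complete separable $M$.
\begin{itemize}
\item A $1$-Lipschitz map of base spaces induces a $1$-Lipschitz map of Wasserstein spaces.
\item If $M$ is a length space, then so is $\PPP_p(M)$, see \cite{Lis}.
\item The function $W_p^p$ is jointly convex \cite[Theorem 4.8]{Vil}. Hence for an $L$-Lipschitz map $f$ from a compact space $\Gamma$ to $\PPP_p(M)$, the map $\mu\mapsto\int f\,d\mu$ from $\PPP_p(\Gamma)$ to $\PPP_p(M)$ is $L$-Lipschitz.
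\end{itemize}

\begin{definition}
For a finite metric space $S$, let $\Gamma(S)$ be the metric graph in which every two points $s\ne s'$ of $S$ are joined by an edge of length $d(s,s')$. Let $\lambda_{ss'}$ be the uniform probability measure on this edge, and let $\lambda_{ss}=\delta_s$. For probability vectors $a,b$ on $S$ we put
$$[a,b]=\sum_{s,s'\in S}a_sb_{s'}\lambda_{ss'}\in\PPP_p(\Gamma(S)).$$
\end{definition}

For a Lipschitz function $h$ on $\Gamma(S)$ we denote by $|h'|$ the absolute value of its derivative along the edges, with the convention $|h'|=0$ at the vertices. Then
\begin{equation}\label{edge}
|h(s)-h(s')|,\ \ \Big|\int h\,d\lambda_{ss'}-h(s')\Big|\ \le\ d(s,s')\int|h'|\,d\lambda_{ss'}.
\end{equation}

\begin{proposition}\label{Reduce}
Let $S\subset X$ be finite. Suppose that $\Psi:X\to\PPP_p(\Gamma(S))$ is $K$-Lipschitz and $\Psi(s)=\delta_s$ for $s\in S$. Then for every complete separable length space $M$, every $L$-Lipschitz map $f:S\to\PPP_p(M)$ has a $2KL$-Lipschitz extension to $X$.
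\end{proposition}
\begin{proof}
Since $\PPP_p(M)$ is a length space, $f$ extends edge by edge to a $2L$-Lipschitz map on $\Gamma(S)$. Put $F(x)=\int f\,d\Psi(x)$.
\end{proof}

Let $a=a(t)$ be a Lipschitz curve of probability vectors. At a time when it is differentiable, $a_i=0$ implies $\dot a_i=0$. We define
$$I(a)=\|\dot a/a\|_{L_p(a)}=\Big(\sum_{a_i>0}a_i^{1-p}|\dot a_i|^p\Big)^{1/p},$$
and similarly for curves of probability densities.

\begin{proposition}\label{Score}
The following hold at almost every time.
\begin{enumerate}
\item If $a=b/\sum_ib_i$ with $b_i\ge0$, then $I(a)^p\le2^p\sum_{b_i>0}b_i^{1-p}|\dot b_i|^p\big/\sum_ib_i$.
\item Taking the image of $a$ under a fixed map does not increase $I(a)$.
\item If $\phi$ and all $a^j$ are probability vectors, then
$$I\Big(\sum_j\phi_ja^j\Big)\le I(\phi)+\max_{j:\,\phi_j>0}I(a^j).$$
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), the function $\dot a/a$ equals $\dot b/b$ minus its mean. In (2), $\dot a/a$ is replaced by a conditional expectation. For (3), apply (2) to the vector $(\phi_ja^j_s)_{j,s}$, whose logarithmic derivative is $\dot\phi_j/\phi_j+\dot a_s^j/a_s^j$.
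\end{proof}

\section{Measures on graphs}\label{Graphs}

The first lemma is the duality argument of Kuwada \cite{Kuw} in the form that we need.

\begin{lemma}\label{Kuwada}
Let $\mu_t=\sum m_{ss'}(t)\lambda_{ss'}$, $t\in[0,1]$, be probability measures on $\Gamma(S)$ with Lipschitz coefficients $m_{ss'}$. Suppose that for almost every $t$ and all Lipschitz $h$,
$$\Big|\int h\,d\dot\mu_t\Big|\le K\|h'\|_{L_q(\mu_t)}.$$
Then $W_p(\mu_0,\mu_1)\le K$.
\end{lemma}
\begin{proof}
For a Lipschitz function $h=h_0$ put
$$h_t(y)=\min_z\Big(h(z)+\frac{d(y,z)^p}{p\,t^{p-1}}\Big).$$
This function is Lipschitz on $[0,1]\times\Gamma(S)$. Let $z$ be a minimizer and $D=d(y,z)$. Keeping $z$ fixed and varying $t$ or $y$, we get $\partial_th_t(y)\le-\frac1q(D/t)^p$ and $|h_t'|(y)\le(D/t)^{p-1}$ wherever these derivatives exist. Thus for almost every $t$ we have $\partial_th_t\le-\frac1q|h_t'|^q$ at all vertices and almost everywhere on the edges. Hence
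$$\frac d{dt}\int h_t\,d\mu_t\le K\|h_t'\|_{L_q(\mu_t)}-\frac1q\|h'_t\|^q_{L_q(\mu_t)}\le\frac{K^p}p.$$
By Kantorovich duality, $\frac1pW_p^p(\mu_0,\mu_1)$ is the supremum over $h$ of $\int h_1\,d\mu_1-\int h_0\,d\mu_0$.
\end{proof}

The next lemma explains why we replace the vector $a$ by the measure $[a,a]$.

\begin{lemma}\label{Square}
Let $a(t)$ be a Lipschitz curve of probability vectors on $S$. At a time when it is differentiable and its support has diameter at most $D$, we have for every Lipschitz $h$
$$\Big|\frac d{dt}\int h\,d[a,a]\Big|\le2D\,I(a)\,\|h'\|_{L_q([a,a])}.$$
\end{lemma}
\begin{proof}
Since $\sum_s\dot a_s=0$, the derivative equals
$$2\sum_{s,s'}\dot a_sa_{s'}\Big(\int h\,d\lambda_{ss'}-h(s')\Big).$$
Apply (\ref{edge}) and H\"older's inequality.
\end{proof}

For the rest of this section $X$ is a normed space, $S\subset X$ is finite and nonempty, and $\rho(x)=\dist(x,S)$.

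\begin{definition}\label{Good}
A \emph{kernel at scale $r$} is a locally Lipschitz map $a^r$ from the set $\{\rho<2r\}$ to probability vectors on $S$, such that $a^r(x)$ is supported in $B(x,4r)$. A point $y$ with $2\rho(y)\le r$ is \emph{$\beta$-good at scale $r$} if along every unit speed line we have $I(a^r)\le\beta/r$ at almost all times when the line is at distance less than $r$ from $y$.
\end{definition}

The following lemma glues kernels at different scales. It is the main step in the proof of Theorem \ref{Upper}.

\begin{lemma}\label{Glue}
Let $J\ge1$ be an integer and $R=4\cdot5^J$. Suppose that a kernel is given at every scale $5^j$, $j\in\Z$. Suppose also that for every $y\notin S$, among any $J$ consecutive scales $5^j\ge2\rho(y)$ there is one at which $y$ is $\beta$-good. Then there is a map $\Psi:X\to\PPP_p(\Gamma(S))$ with $\Psi(s)=\delta_s$ for $s\in S$ and with Lipschitz constant at most $48\beta+240pR^{p+1}$.
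\end{lemma}
\begin{proof}
Write $r_j=5^j$, and let $a^j$ be the kernel at scale $r_j$. Let $G_j$ be the set of points $y\notin S$ which satisfy $2\rho(y)\le r_j\le R\rho(y)/2$ and are $\beta$-good at scale $r_j$. By assumption these sets cover $X\setminus S$. On $X\setminus S$ we define
$$\psi_j=\Big(1-\frac{2\dist(\cdot,G_j)}{\rho}\Big)_+,\qquad\phi_j=\frac{\psi_j^p}{\sum_i\psi_i^p},\qquad\bar a=\sum_j\phi_ja^j.$$
If $\psi_j(x)>0$, then $\|x-y\|<\rho(x)/2$ for some $y\in G_j$. It follows that
\begin{equation}\label{range}
\rho(x)\le r_j\le R\rho(x)
\end{equation}
and $\|x-y\|<r_j$. In particular the sums are locally finite, and the products $\phi_ja^j$ are locally Lipschitz. Put $\eta=R^{-p}$ and
$$\Psi=(1-\eta)\sum_j\phi_j[a^j,a^j]+\eta\,[\bar a,\bar a].$$
The last term provides the edges along which mass passes between scales. The support of $\bar a(x)$ lies in $B(x,4R\rho(x))$, so $\Psi=\delta_s$ in a punctured neighborhood of each $s\in S$. We set $\Psi(s)=\delta_s$.

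Fix a unit speed line. All estimates below hold at almost every time when the line is outside $S$. By Definition \ref{Good} we have $I(a^j)\le\beta/r_j$ whenever $\phi_j>0$. Further, $|\dot\psi_j|\le3/\rho$ and $\max_j\psi_j=1$, and by (\ref{range}) at most $R$ of the $\psi_j$ are positive. So Proposition \ref{Score} gives
$$I(\phi)\le\frac{6pR}\rho,\qquad I(\bar a)\le\frac{\beta+6pR}\rho.$$

Fix a Lipschitz function $h$. Put $H_j=\int h\,d[a^j,a^j]$, $\bar H=\int h\,d[\bar a,\bar a]$ and
$$A=\|h'\|_{L_q(\Psi)},\qquad A_1=\Big(\sum_j\phi_j\|h'\|^q_{L_q([a^j,a^j])}\Big)^{1/q},\qquad A_2=\|h'\|_{L_q([\bar a,\bar a])}.$$
Then $A_1\le2A$ and $A_2\le\eta^{-1/q}A=R^{p-1}A$. The derivative of $\int h\,d\Psi$ is at most
$$\sum_j\phi_j|\dot H_j|+\eta\,|\dot{\bar H}|+\Big|\sum_j\dot\phi_jH_j\Big|$$
in absolute value. The supports of $a^j$ and $\bar a$ have diameters at most $8r_j$ and $8R\rho$. Hence Lemma \ref{Square} yields
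$$\sum_j\phi_j|\dot H_j|\le16\beta A_1\le32\beta A,\qquad
\eta\,|\dot{\bar H}|\le16\eta R(\beta+6pR)A_2\le16(\beta+6pR)A.$$

For the third term let $m=\sum_s\bar a_sh(s)$. If $\phi_j>0$, then comparing both $H_j$ and $m$ with $\sum_sa^j_sh(s)$ by means of (\ref{edge}), we obtain
$$|H_j-m|\le8R\rho\Big(\int|h'|\,d[a^j,a^j]+\int|h'|\,d[a^j,\bar a]\Big).$$
Note that $\sum_j\dot\phi_j=0$ and $\sum_j\phi_j[a^j,\bar a]=[\bar a,\bar a]$. By H\"older's inequality,
$$\Big|\sum_j\dot\phi_jH_j\Big|=\Big|\sum_j\dot\phi_j(H_j-m)\Big|\le8R\rho\,I(\phi)(A_1+A_2)\le144pR^{p+1}A.$$
The three terms add up to at most $(48\beta+240pR^{p+1})A$. Lemma \ref{Kuwada}, applied to the segments of the line, finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{Upper}}\label{SecUpper}

By Proposition \ref{Reduce} and Lemma \ref{Glue} it remains to construct kernels.

\begin{proof}[Proof of Theorem \ref{Upper}(1)]
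Every metric space embeds isometrically in a normed space, so we may assume that $X$ is normed. As in \cite{LN}, we gain the factor $\log\log N$ by choosing among many scales. Put
$$J=\Big\lceil\frac{\log\log N}{4(p+1)}\Big\rceil,\qquad k=p+\frac{\log N}J.$$
Let $u_s(x)=(1-\|x-s\|/4r)_+$ and $a^r_s=u_s^k/\sum_{s'}u_{s'}^k$. This is a kernel at scale $r$.

Let $\nu(y,r)=|S\cap B(y,r)|$. Suppose that $2\rho(y)\le r$ and
\begin{equation}\label{growth}
\nu(y,5r)\le e^k\nu(y,r).
\end{equation}
If $\|x-y\|<r$, then at most $\nu(y,5r)$ of the numbers $u_s(x)$ are positive, and $\sum u_s^k\ge2^{-k}\nu(y,r)$. By H\"older's inequality,
$$\frac{\sum u_s^{k-p}}{\sum u_s^k}\le\Big(\frac{\nu(y,5r)}{\sum u_s^k}\Big)^{p/k}\le(2e)^p.$$
Since $|\dot u_s|\le1/4r$, Proposition \ref{Score}(1) gives $I(a^r)\le ek/r$. Thus $y$ is $ek$-good at scale $r$.

If (\ref{growth}) failed at $J$ consecutive scales $5^j\ge2\rho(y)$, we would have $N>e^{kJ}\ge N$. So Lemma \ref{Glue} applies with $\beta=ek\le C_p\log N/\log\log N$. Finally $R^{p+1}\le C_p\sqrt{\log N}$ by the choice of $J$.
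\end{proof}

\begin{proof}[Proof of Theorem \ref{Upper}(2,3)]
Let $\dim X=n$, $m=\lceil p\rceil$ and $k=n+m$. Let $z$ be a random vector with density $\kappa$ proportional to $(1-\|z\|^2)_+^k$. Fix a Borel nearest point map $P:X\to S$, and let $a^r(x)$ be the distribution of $P(x+rz)$. Since $\|P(x+rz)-x\|\le2r+\rho(x)$, this is a kernel at scale $r$. By Proposition \ref{Score}(2), along a line with unit direction $v$ we have
$$r\,I(a^r)\le\big(\E|\partial_v\log\kappa(z)|^p\big)^{1/p}\le2k\,\Big(\E\Big|\frac{\partial_v\|z\|}{1-\|z\|^2}\Big|^p\Big)^{1/p}.$$
The variable $\|z\|^2$ has the beta distribution with parameters $n/2$ and $k+1$, so
$$\E(1-\|z\|^2)^{-m}=\prod_{i=0}^{m-1}\frac{n/2+k-i}{k-i}\le\Big(\frac32\Big)^m.$$
The derivative $\partial_v\|z\|$ depends only on $z/\|z\|$, which is independent of $\|z\|$. It is at most $1$ in absolute value. For $X=\ell_2^n$ it is a coordinate of a uniform point on the sphere, and its $L_p$ norm is at most $C\sqrt{p/n}$.

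Thus every point $y$ is $\beta$-good at every scale $r\ge2\rho(y)$, where $\beta=C_pn$ in general and $\beta=C_p\sqrt n$ for $X=\ell_2^n$. Apply Lemma \ref{Glue} with $J=1$.
\end{proof}

\section{Traces and proof of Theorem \ref{Lower}}\label{SecLower}

Let $E=\ell_2^n$, with norm $|\cdot|$. Let $B\subset E$ be the ball of radius $4n$ about the origin, and let $S_n$ be a maximal $1$-separated subset of $B$. Every point of $B$ is at distance less than $1$ from $S_n$, and comparing volumes gives
\begin{equation}\label{size}
|S_n|\le(8n+1)^n.
\end{equation}

\begin{definition}\label{Spread}
Let $0<\sigma\le1$. A finite-dimensional normed space $X$ containing $E$ as a linear subspace is \emph{$\sigma$-spread} if $c_0|u|\le\|u\|\le|u|$ for $u\in E$, and there are jointly distributed random vectors $v\in X$ and $g\in E$ such that $\|v\|\le1$ and
$$\E\<g,u\>v=\sigma u,\qquad\big(\E|\<g,u\>|^q\big)^{1/q}\le\sqrt q\,|u|\qquad(u\in E).$$
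Here $c_0>0$ is an absolute constant small enough for the examples below.
\end{definition}

\begin{example}\label{Three}
\begin{enumerate}
\item Let $\Theta$ be a finite $\frac12$-net in the unit sphere of $E$. Embed $E$ in $X=\ell_\infty(\Theta)$ by $u\mapsto(\<u,\theta\>)_{\theta\in\Theta}$. Let $g$ be a standard Gaussian vector and $v=(\operatorname{sign}\<g,\theta\>)_{\theta\in\Theta}$. Then $X$ is $\sigma$-spread with $\sigma=\sqrt{2/\pi}$.
\item Let $X=E$, let $g$ be a standard Gaussian vector and $v=g/|g|$. Then $X$ is $\sigma$-spread with $\sigma=\E|g|/n\ge1/(2\sqrt n)$.
\item Let $p\ge2$ and $X=\ell_1^{2n}$. By Kashin's theorem \cite{Kas}, $X$ has an $n$-dimensional subspace $E$ on which the Euclidean norm $|u|=(2n\sum u_j^2)^{1/2}$ satisfies $c_0|u|\le\|u\|_1\le|u|$. Choose an index $j$ uniformly at random, let $v=e_j$, and define $g\in E$ by $\<g,u\>=2nu_j$. Then $\E\<g,u\>v=u$ and $\E\<g,u\>^2=|u|^2$. Since $q\le2$, the space $X$ is $1$-spread.
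\end{enumerate}
\end{example}

We will test measures against maps $\Pi:M\to E$ of the following two kinds, which we call \emph{admissible}.
\begin{itemize}
\item $M=\R^3$, and $\Pi$ is smooth and bounded together with its first and second derivatives.
\item $M$ is a finite metric graph, $\Pi$ is continuous and $C^1$ on each edge, and its derivative vanishes at the ends of each edge.
\end{itemize}
In both cases $D\Pi(y)$ is an operator from a Euclidean space of dimension at most $3$ to $E$. At the vertices of a graph it is zero.

Averaging the derivative of an extension goes back to \cite{Lin,JL}. The additional gain in the next lemma comes from the small rank of $D\Pi$.

\begin{lemma}\label{Trace}
Let $X$ be $\sigma$-spread, let $\Pi:M\to E$ be admissible and let $F:X\to\PPP_p(M)$ be $K$-Lipschitz. Suppose that
\begin{enumerate}
\item $\int\Pi\,dF(s)=s$ for all $s\in S_n$,
\item $K\big(\int\|D\Pi\|^q\,dF(x)\big)^{1/q}\le\Lambda$ whenever $\dist(x,S_n)<2$.
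\end{enumerate}
Then $\Lambda\ge\sigma n/(6\sqrt q)$.
\end{lemma}
\begin{proof}
We may assume that $\Lambda\le n$. Define a Lipschitz map $G:X\to E$ by $G(x)=\int\Pi\,dF(x)$.

Fix $g\in E$ and let $h=\<g,\Pi\>$. The function $|D\Pi^*g|$ is bounded and uniformly continuous on $M$. Let $\omega$ be its modulus of continuity. Integrating along a geodesic gives
$$|h(y')-h(y)|\le d(y,y')\big(|D\Pi(y)^*g|+\omega(d(y,y'))\big).$$
We integrate this against an optimal coupling of $F(x)$ and $F(x')$ and use H\"older's inequality. As $x'\to x$, the distance $d(y,y')$ tends to $0$ in probability, so the term with $\omega$ tends to $0$ in $L_q$. Hence
\begin{equation}\label{slope}
\limsup_{x'\to x}\frac{|\<g,G(x')-G(x)\>|}{\|x'-x\|}\le K\,\|D\Pi^*g\|_{L_q(F(x))}.
\end{equation}
By (2), the right side is at most $\Lambda|g|$ when $\dist(x,S_n)<2$. Join a point $x\in B$ to a nearest point of $S_n$ by a segment. Using (1) we obtain
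\begin{equation}\label{close}
|G(x)-x|\le\Lambda+1\le2n\qquad(x\in B).
\end{equation}

Now let $(v,g)$ be as in Definition \ref{Spread}. For every linear map $T:X\to E$ and an orthonormal basis $(u_i)$ of $E$,
$$\E\<g,Tv\>=\sum_i\big\<u_i,T(\E\<g,u_i\>v)\big\>=\sigma\tr(T|_E).$$
For each $y\in M$ the vector $D\Pi(y)^*g$ has at most three coordinates, so
$$\big(\E|D\Pi(y)^*g|^q\big)^{1/q}\le3\sqrt q\,\|D\Pi(y)\|.$$
Let $x$ be a point of differentiability of $G$ with $\dist(x,S_n)<2$. By (\ref{slope}), Jensen's inequality and Fubini's theorem,
$$\sigma\tr(DG(x)|_E)=\E\<g,DG(x)v\>\le K\Big(\int\E|D\Pi^*g|^q\,dF(x)\Big)^{1/q}\le3\sqrt q\,\Lambda.$$

By Rademacher's theorem this holds for almost every such $x$. Let $G_\ee$ be a mollification of $G$ in $X$ with radius $\ee<1$. Then the vector field $G_\ee|_E$ has divergence at most $3\sqrt q\,\Lambda/\sigma$ at every point of $B$. On the other hand, the mean of the divergence over $B$ is $n/(4n)$ times the mean of the normal component over $\partial B$. By (\ref{close}), the limit of the latter mean as $\ee\to0$ is at least $2n$. Thus $n/2\le3\sqrt q\,\Lambda/\sigma$.
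\end{proof}

\begin{proposition}\label{GraphLower}
Let $\Gamma_n=\Gamma(S_n)$, where $S_n$ carries the Euclidean metric, and let $X$ be $\sigma$-spread. The map $s\mapsto\delta_s$ from $S_n\subset X$ to $\PPP_p(\Gamma_n)$ is $c_0^{-1}$-Lipschitz, and each of its extensions to $X$ has Lipschitz constant at least $\sigma n/(9\sqrt q)$.
\end{proposition}
\begin{proof}
The first claim is clear. Parametrize the edge from $s$ to $s'$ affinely by $\tau\in[0,1]$ and put $\Pi=s+(3\tau^2-2\tau^3)(s'-s)$ on it. This defines an admissible map with $\|D\Pi\|\le3/2$. If $F$ is a $K$-Lipschitz extension, Lemma \ref{Trace} applies with $\Lambda=3K/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lower}]
Rescale $\Gamma_n$ to have diameter $2^{-n}$, and let $M_0$ be the union of these graphs glued at one common point. It is a compact geodesic space, and each rescaled $\Gamma_n$ is a $1$-Lipschitz retract of it. So the lower bounds of Proposition \ref{GraphLower} hold for the target $\PPP_p(M_0)$.

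For (1), take the largest $n$ with $(8n+1)^n\le N$. Then $n\ge c\log N/\log\log N$, and we use (\ref{size}) and Example \ref{Three}(1). Parts (2) and (3) follow from Example \ref{Three}(2) and (3). For odd $n$ in (3) we pass to the subspace $\ell_1^{n-1}$.
\end{proof}

\section{Wasserstein spaces over $\R^3$}\label{SecEucl}

We imitate the graph $\Gamma_n$ by chains of atoms. Such chains were used by Andoni, Naor and Neiman \cite{ANN} to embed snowflakes in $\PPP_p(\R^3)$. We add to their construction a test map whose derivative vanishes on all the atoms, in the spirit of Whitney's example \cite{Whi}.

\begin{lemma}\label{Chains}
There exist $w>0$, a finite set $A\subset\R^3$, probability measures $f(s)$, $s\in S_n$, supported on $A$, and an admissible map $\Pi:\R^3\to E$ such that
\begin{enumerate}
\item $W_p(f(s),f(s'))\le w|s-s'|$,
\item $\int\Pi\,df(s)=s$,
\item $\|D\Pi(y)\|\le C_p\,w^{-p}\dist(y,A)^{p-1}$ for all $y\in\R^3$.
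\end{enumerate}
\end{lemma}
\begin{proof}
Choose points $a_s\in\R^3$, $s\in S_n$, in general position, so that the segments $[a_s,a_{s'}]$ meet only at common endpoints. Let $\psi:[0,1]\to[0,1]$ equal $0$ on $[0,\frac13]$, equal $1$ on $[\frac23,1]$ and be affine in between. Define $\Pi_0$ on the union of the segments by
$$\Pi_0\big(a_s+\tau(a_{s'}-a_s)\big)=s+\psi(\tau)(s'-s).$$
This map is constant near each $a_s$. Hence there is $\eta>0$ such that any two points which lie on different segments and have different images are at distance at least $\eta$.

Let $\ee>0$ be small. Divide $[a_s,a_{s'}]$ into $k$ equal parts of length $\delta$, where $k=k(s,s')$ is the least integer with
$$k\delta^p=k^{1-p}|a_s-a_{s'}|^p\le\ee|s-s'|.$$
For small $\ee$ all the numbers $k$ are large, and therefore $k\delta^p\ge\ee|s-s'|/2$. Let $A$ be the set of all division points, including the endpoints. We claim that
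\begin{equation}\label{holder}
|\Pi_0(a)-\Pi_0(a')|\le6\ee^{-1}|a-a'|^p\qquad(a,a'\in A).
\end{equation}
If $a$ and $a'$ are $i$ steps apart on one segment, the left side is at most
$$3i|s-s'|/k\le6\ee^{-1}i\delta^p\le6\ee^{-1}(i\delta)^p.$$
If they lie on different segments, (\ref{holder}) holds as soon as $8n\le6\ee^{-1}\eta^p$. Fix such an $\ee$.

Next we extend $\Pi_0|_A$ to $\R^3$ by Whitney's formula $\widetilde\Pi=\sum_i\varphi_i\Pi_0(a_i)$, see \cite[Chapter VI]{Stein}. Here $(\varphi_i)$ is a smooth partition of unity on $\R^3\setminus A$ of bounded multiplicity and $a_i\in A$. On the support of $\varphi_i$ we have
$$|y-a_i|\le C\dist(y,A),\qquad\|D^l\varphi_i(y)\|\le C\dist(y,A)^{-l}\quad(l=1,2).$$
The map $\widetilde\Pi$ is bounded and equals $\Pi_0(a)$ near each $a\in A$, so it is admissible. Since $\sum_iD\varphi_i=0$, inequality (\ref{holder}) gives
$$\|D\widetilde\Pi(y)\|\le C_p\,\ee^{-1}\dist(y,A)^{p-1}.$$

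Finally let $Q=|A|+1$, $w=(\ee/Q)^{1/p}$ and
$$f(s)=\frac1Q\Big(\delta_{a_s}+\sum_{a\in A}\delta_a\Big),\qquad\Pi=Q\,\widetilde\Pi-\sum_{a\in A}\Pi_0(a).$$
Properties (2) and (3) are immediate. To pass from $f(s)$ to $f(s')$, move mass $1/Q$ across each of the $k$ parts of $[a_s,a_{s'}]$. This shows that $W_p^p(f(s),f(s'))\le k\delta^p/Q\le w^p|s-s'|$. Since $|s-s'|\ge1$ for $s\ne s'$, property (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Eucl}]
Since $\R^3$ is a $1$-Lipschitz retract of $\R^d$, we may assume that $d=3$. Let $X$ be $\sigma$-spread, and let $f$ be given by Lemma \ref{Chains}. It is $c_0^{-1}w$-Lipschitz on $S_n\subset X$. Let $F$ be a $Kw$-Lipschitz extension of $f$ to $X$.

Suppose that $\|x-s\|<2$ for some $s\in S_n$. The measure $f(s)$ is supported on $A$, so
$$\|\dist(\cdot,A)\|_{L_p(F(x))}\le W_p(F(x),f(s))\le2Kw.$$
As $(p-1)q=p$, Lemma \ref{Chains}(3) implies
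$$Kw\Big(\int\|D\Pi\|^q\,dF(x)\Big)^{1/q}\le Kw\cdot C_pw^{-p}(2Kw)^{p-1}=2^{p-1}C_pK^p.$$
Now Lemma \ref{Trace} gives $K\ge c_p(\sigma n)^{1/p}$. The two estimates follow from Example \ref{Three}(2) and (1), with $n$ chosen in the second case as in the proof of Theorem \ref{Lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NoBall}]
By the previous proof, for each $m$ there are a finite set $T_m\subset\ell_2$ and a $1$-Lipschitz map $f_m$ from $T_m$ to finitely supported measures in $\PPP_p(\R^d)$ with no $m$-Lipschitz extension to $\ell_2$. Translate the sets $T_m$ one after another so far apart that the union of the maps $f_m$ is $1$-Lipschitz. This proves (1).

For (2) we use \cite[Theorem 1.11]{MN}. Suppose that $Y$ has metric Markov cotype $2$ and admits a $W_2$-Lipschitz barycenter map on finitely supported measures. That theorem provides $K<\infty$ such that every $1$-Lipschitz map from a subset of $\ell_2$ to $Y$ has a $K$-Lipschitz extension to any finite number of additional points.

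For $p\le2$, mixing is such a barycenter map on $Y=\PPP_p(\R^d)$. Suppose that $Y$ has metric Markov cotype $2$, and take $m>K$. Let $B'\subset\R^d$ be a closed ball containing the supports of all values of $f_m$. Composing with the nearest point projection to $B'$, we may assume that the extensions of $f_m$ take values in the compact space $\PPP_p(B')$. A diagonal argument then gives a $K$-Lipschitz extension of $f_m$ to $\ell_2$, a contradiction.
\end{proof}

\section{Submetries and open questions}\label{SecSubm}

The constant $M_2(X)$ is the least $K$ such that
$$\E d(f(Z_t),f(Z_0))^2\le K^2t\,\E d(f(Z_1),f(Z_0))^2$$
for every stationary reversible Markov chain $(Z_t)$ on a finite set, every map $f$ from this set to $X$ and every $t\ge1$. A \emph{submetry} is a map which sends every closed ball onto the closed ball of the same radius about the image of its center. We use that $M_2\le30$ for trees \cite{NPSS} and that $M_2=1$ for circles \cite{Zol}.

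The space in Theorem \ref{Subm} records the recent past of a walk on $Y$ in several trees. It is modeled on the graphs of Diestel and Leader \cite{DL}.

\begin{proof}[Proof of Theorem \ref{Subm}]
Fix an integer $R\ge1$ which is at least the diameter of $Y$. A \emph{walk} is a sequence of vertices in which consecutive terms are equal or adjacent. Let $\mathcal T$ be the tree whose vertices are the finite walks, including the empty one. Each nonempty walk is joined to the walk obtained by deleting its last term.

A \emph{history} is a walk $(y_i)_{i\le t}$ indexed by all integers up to some $t\in\Z$. Given a history and $c\in\{0,1,2\}$, let $u_c\in[0,3R)$ be the residue of $t-cR$ modulo $3R$. Put $l_c=\min\{u_c,6R-2u_c\}$ and
$$\tau_c=(y_{t-u_c+1},\dots,y_{t-u_c+l_c})\in\mathcal T.$$
Thus $\tau_c$ records the walk for $2R$ steps and is then erased from the end at double speed. The \emph{state} of the history is $(t\bmod3R,\tau_0,\tau_1,\tau_2)$. Let $X$ be the finite set of all states. Let $D$ be the sum of the four coordinate distances, where the first is taken in the cycle of length $3R$.

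Let $x,x'$ be the states of two histories which end at the vertices $y,y'$. We claim that
\begin{equation}\label{record}
d_Y(y,y')\le4D(x,x').
\end{equation}
Write $D=D(x,x')$. If $D\ge R/2$, there is nothing to prove. Otherwise choose $c$ with $R\le u_c<2R$ for the first history. Then $\tau_c$ has at least $R$ terms and ends at $y$. Since $d_{\mathcal T}(\tau_c,\tau_c')\le D<R$, the walks $\tau_c$ and $\tau_c'$ have the same first term. So their last terms are at distance at most $D$ in $Y$. Moreover $u_c'<2R+D$, and hence $u_c'-l_c'\le3D$. Thus the last term of $\tau'_c$ is within $3D$ of $y'$, and (\ref{record}) follows.

In particular the state determines the last vertex of the history. This defines a map $\chi:X\to Y$. We equip $X$ with the metric
$$d_X(x,x')=\max\big\{D(x,x')/7,\ d_Y(\chi(x),\chi(x'))\big\},$$
for which $\chi$ is $1$-Lipschitz. Appending one vertex to a history changes the first coordinate of its state by $1$ and each of the others by at most $2$. So it moves the state by at most $1$ in the metric $d_X$. Therefore every path of length $j$ starting at $\chi(x)$ lifts to a path of length at most $j$ starting at $x$, and $\chi$ is a submetry.

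The square of $D$ lies between the sum of the squares of the four coordinate distances and four times this sum. Hence $M_2(X,D)\le60$. By (\ref{record}) we have $D/7\le d_X\le4D$, and so $M_2(X,d_X)\le28\cdot60=1680$.
\end{proof}

The proof of Lemma \ref{Chains} uses three dimensions to keep the segments disjoint. We do not know the answers to the following questions.

\begin{Question}
Is $e(\ell_2,\PPP_2(\R^2))$ finite?
\end{Question}

\begin{Question}
What is the order of growth of $e(\ell_2^n,\PPP_2(\R^3))$? By Theorems \ref{Upper} and \ref{Eucl} it lies between $n^{1/4}$ and $n^{1/2}$.
\end{Question}

\end{document}
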